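\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Stationary Subelliptic Harmonic Maps With Singular Sets of Positive Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Evans--Bethuel partial regularity theorem does not extend to subelliptic harmonic maps. On a bounded domain in any Carnot group other than the Euclidean spaces and the first Heisenberg group, we construct smooth subelliptic harmonic maps into a fixed closed Riemannian manifold which converge strongly to a stationary map that is discontinuous on a set of nearly full measure. On the same groups, the monotonicity inequality and the $\varepsilon$-regularity theorem fail even for smooth maps.
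\end{abstract}

\section{Introduction}

Let $G$ be a Carnot group with homogeneous dimension $Q$ and orthonormal horizontal frame $X_1,\dots,X_m$ (see Section \ref{s2}). Let $\Omega\subset G$ be open and let $(N,h)$ be a closed Riemannian manifold. A map $f:\Omega\to N$ has horizontal energy
\[
E_H(f;\Omega)=\frac12\int_\Omega|d_Hf|^2=\frac12\int_\Omega\sum_{i=1}^m|df(X_i)|^2 .
\]
Its critical points are the subelliptic harmonic maps of Jost and Xu \cite{JX}. In local coordinates they satisfy
\begin{equation}\label{EL}
\Delta_Hf^c+\Gamma^c_{ab}(f)\sum_iX_if^a\,X_if^b=0,\qquad \Delta_H=\sum_iX_i^2 .
\end{equation}
On the Heisenberg group $\mathbb H^n$ these are the pseudo-harmonic maps of Barletta, Dragomir and Urakawa \cite{BDU}.

The basic regularity problem is to bound the singular set of a weak solution. On an $n$-dimensional Riemannian domain, Rivi\`ere \cite{Ri} showed that a weak solution may be discontinuous everywhere. For stationary maps, Evans \cite{Ev} (spheres) and Bethuel \cite{Be} (all closed targets) proved that the singular set is $\mathcal H^{n-2}$-null. Earlier, Schoen \cite{Sc} had obtained $\varepsilon$-regularity for smooth harmonic maps and partial regularity for their limits. These results rest on the monotonicity formula \cite{Pr}. In the subelliptic setting, Jost and Xu \cite{JX} proved regularity for maps into small convex balls, and Haj\l asz and Strzelecki \cite{HS} treated $Q$-harmonic maps into spheres. The work closest to ours is that of Wang \cite{Wa}, who proved smoothness on Carnot groups near points where the scaled energy $\rho^{2-Q}E_H$ is small on all small balls. This gives an $\mathcal H^{Q-2}$-null singular set for maps obeying a monotonicity inequality. Such an inequality is sometimes built into the word ``stationary''; here that word refers only to the variational condition. To our knowledge, it has remained open whether stationary maps, or even strong limits of smooth solutions, are partially regular.

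In this paper we answer the question negatively for every Carnot group other than $\R^m$ and $\mathbb H^1$. A strong limit of smooth subelliptic harmonic maps into one closed manifold can be discontinuous outside a set of arbitrarily small measure (Theorem \ref{main}). Monotonicity and $\varepsilon$-regularity fail as well (Corollary \ref{eps}). The cause is a commutator term in the conservation law. It couples the horizontal stress to mixed components of $f^*h$ which the energy does not see, and it allows smooth solutions of arbitrarily small energy concentrated along a central line. We construct a smooth target metric to fit the map, as White \cite{Wh} did for non-unique tangent maps. The use of $C^\infty$-small changes of metric to prescribe a closed singular set appears in Simon's work on minimal hypersurfaces \cite{Si}. We make no claim about $\mathbb H^1$, energy minimizers, or real-analytic targets.

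The sections are organized as follows. Section \ref{s2} fixes the notation and reduces the problem to three kinds of groups; Section \ref{s3} solves the conservation law with compact support; Section \ref{s4} constructs the concentrated solutions; Section \ref{s5} combines infinitely many of them.

\section{Carnot Groups and Subelliptic Harmonic Maps}\label{s2}

In this section, we collect the definitions and identities used later. A general reference is \cite{BLU}. A Carnot group $G$ is a simply connected Lie group with stratified Lie algebra $V_1\oplus\dots\oplus V_s$ and an inner product on $V_1$. Choose a left-invariant frame $X_1,\dots,X_d$ with $X_a\in V_{\nu_a}$, such that $X_1,\dots,X_m$ is an orthonormal basis of $V_1$. Let $\theta^a$ be the dual coframe and $H$ the bundle spanned by $V_1$. The index $i$ always runs from $1$ to $m$. The dilations are $\delta_r$, and $Q=\sum_a\nu_a$. Integrals are taken in Haar measure, for which each $X_a$ is divergence free. The space $W^{1,2}_H$ consists of the $u\in L^2$ with all $X_iu\in L^2$.

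For a symmetric $2$-tensor $k$ on $G$, put $\tr_Hk=\sum_ik(X_i,X_i)$ and define the $1$-form
\begin{equation}\label{S}
\cS(k)(Y)=\sum_i\Big(X_i\big(k(X_i,Y)\big)-k(X_i,[X_i,Y])\Big)-\frac12Y(\tr_Hk).
\end{equation}
If $k$ or $V$ has compact support, then
\begin{equation}\label{parts}
\int\cS(k)(V)=-\int\Big(\sum_ik(X_i,[X_i,V])-\frac12\tr_Hk\,\dv V\Big).
\end{equation}

The tension field of a smooth map is $\tau(f)=\sum_i\nabla_{X_i}df(X_i)$, and we call $f$ harmonic if $\tau(f)=0$. The covector $\cT_h(f)=h(\tau(f),\cdot)$ has components
\[
\cT_h(f)_c=\sum_i\Big(X_i\big(h_{cb}(f)X_if^b\big)-\frac12\partial_ch_{ab}(f)\,X_if^aX_if^b\Big).
\]
This expression is linear in $h$, and it defines a covector for every symmetric tensor $h$. If the function $q$ vanishes on the image of $f$, it gives
\begin{equation}\label{q}
\cT_{qh}(f)=-\frac12\tr_H(f^*h)\,dq .
\end{equation}
The next lemma is the horizontal form of the Baird--Eells conservation law \cite{BE}.

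\begin{lemma}\label{stress}
For every smooth map $f$ and every symmetric tensor $h$ on the target, $f^*\cT_h(f)=\cS(f^*h)$.
\end{lemma}

\begin{proof}
Both sides are local and linear in $h$, so we may take $h$ to be a metric. Then
\[
X_i\,h(df X_i,df Y)=h(\nabla_{X_i}df X_i,df Y)+h\big(df X_i,\nabla_Ydf X_i+df[X_i,Y]\big).
\]
Sum over $i$.
\end{proof}

In particular, for real functions $u$ and $v$,
\begin{equation}\label{polar}
\cS(du\otimes dv+dv\otimes du)=(\Delta_Hu)\,dv+(\Delta_Hv)\,du .
\end{equation}

\begin{definition}
A weak solution $f\in W^{1,2}_H(\Omega,N)$ of \eqref{EL} is stationary if
\begin{equation}\label{stat}
\int_\Omega\Big(\sum_ih\big(df X_i,df[X_i,V]\big)-\frac12|d_Hf|^2\dv V\Big)=0
\end{equation}
for every smooth compactly supported vector field $V$ whose flow preserves $H$.
\end{definition}

For such $V$, only horizontal derivatives occur in \eqref{stat}. A smooth harmonic map satisfies \eqref{stat} for all compactly supported $V$, by Lemma \ref{stress}. Hence a strong $W^{1,2}_H$-limit of smooth harmonic maps into $N$ is stationary.

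\begin{definition}
A model group is a Carnot group whose only non-zero brackets are given by one of the following.
\begin{enumerate}[(a)]
\item $m=2n\ge4$ and $[X_i,X_j]=b_{ij}T$, where the skew matrix $b$ is invertible.
\item $m=3$ and $[X_1,X_2]=T$. This is $\mathbb H^1\times\R$.
\item $m=2$, $[X_1,X_2]=Z$ and $[X_1,Z]=T$. This is the Engel group.
\end{enumerate}
\end{definition}

\begin{lemma}\label{reduce}
Let $\widetilde G$ be a Carnot group which is neither abelian nor $\mathbb H^1$. There is a surjective graded homomorphism $\varpi$ from $\widetilde G$ to a model group such that, for all smooth $f$,
\[
\tau(f\circ\varpi)=\tau(f)\circ\varpi,\qquad|d_H(f\circ\varpi)|=|d_Hf|\circ\varpi .
\]
\end{lemma}

\begin{proof}
The identities hold for the quotient by any graded ideal, if its first layer carries the quotient inner product. Suppose $m\ge3$. Divide by a hyperplane of $V_2$ and by all higher layers. The bracket becomes a non-zero skew form $b$ on $V_1$, whose kernel is central. If $b$ has rank at least $4$, divide by $\ker b$ to get (a). If it has rank $2$, divide by a hyperplane of $\ker b$ to get (b).

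Suppose $m=2$. Then $V_3\ne0$. Divide by a hyperplane of $V_3$ and by all higher layers, and choose the unit vector $X_2$ to commute with $V_2$. This gives (c).
\end{proof}

Until the proof of Theorem \ref{main}, $G$ is a model group. Let $\pi:G\to G'=G/\exp(\R T)$ be the projection. The group $G'$ is $\R^{2n}$, $\R^3$ or $\mathbb H^1$. In every case its homogeneous dimension satisfies
\[
Q'=Q-s\ge3 .
\]
We write $x'=\pi(x)$, and $|x'|$ denotes a homogeneous norm. A tensor on $G$ is called invariant if it is invariant under the flow of $T$. Its components are then functions on $G'$, on which the $X_a$ act as left-invariant fields and $T$ acts as zero. For invariant $k$ and $V$, formula \eqref{parts} holds with integrals and supports taken in $G'$.

In cases (a) and (b) we use exponential coordinates on $G$. In case (c) we use coordinates in which $X_1=\partial_1$ and $X_2=\partial_2+x_1\partial_3+\frac12x_1^2\partial_4$. In all cases $x=(x_1,\dots,x_d)=(x',t)$, $T=\partial_t$, and
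\begin{equation}\label{coord}
\Delta_Hx_a=0\qquad(1\le a\le d).
\end{equation}

We will use three known results.

\begin{theorem}[\cite{Fo}; Section 5.3 in \cite{BLU}]\label{fund}
If $Q\ge3$, the hypoelliptic operator $-\Delta_H$ has a fundamental solution $\Psi$ which is positive, smooth off the origin, and homogeneous of degree $2-Q$.
\end{theorem}

\begin{theorem}[Kelvin transform; \cite{Ko} for $\mathbb H^1$]\label{kelvin}
Let $\Psi'$ be the fundamental solution on $G'$. There is a smooth involution $I$ of $G'\setminus\{0\}$, with $I\circ\delta_r=\delta_{1/r}\circ I$, such that $\Psi'\cdot(u\circ I)$ is $\Delta_H$-harmonic whenever $u$ is.
\end{theorem}

\begin{theorem}[\cite{LO}]\label{isom}
An isometry between open subsets of a Carnot group, for the Carnot--Carath\'eodory distance, is the restriction of an isometric automorphism followed by a left translation.
\end{theorem}

\section{The Conservation Law}\label{s3}

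In this section, we modify a decaying invariant tensor over a compact set so that it satisfies $\cS=0$ and stays positive definite.

\begin{theorem}\label{conserve}
Let $B\Subset B'\Subset G'$ be connected open sets. Let $\gamma_0$ be a smooth invariant symmetric tensor on $G$ which is positive definite over $B'$. Assume that $\cS(\gamma_0)$ has compact support in $B$ and that
\begin{equation}\label{decay}
|\gamma_0(X_i,X_a)|\le C|x'|^{3-2Q'-\nu_a}\qquad\text{for }|x'|\ge1 .
\end{equation}
Then there is a smooth invariant $k$, compactly supported in $B'$, such that $\gamma_0+k$ is positive definite over $B'$ and $\cS(\gamma_0+k)=0$.
\end{theorem}

We first identify the obstructions. Let $\cK$ be the space of fields $V=\sum_aV^aX_a$ whose coefficients are polynomials on $G'$ and which satisfy $\int_{G'}\cS(k)(V)=0$ for all invariant $k$ of compact support.

\begin{lemma}\label{killing}
The space $\cK$ is finite dimensional. For $V\in\cK$, the polynomial $V^a$ has weighted degree at most $\nu_a$.
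\end{lemma}

\begin{proof}
By \eqref{parts}, a field $V\in\cK$ satisfies
\begin{equation}\label{conf}
[X_i,V]=\sum_{j\le m}A_{ij}X_j,\qquad A+A^{\mathsf T}=2\mu\,\mathrm{Id},\qquad 2\mu=\dv V .
\end{equation}
So its local flow on $G$ preserves $H$ and acts on $H$ by similarities, whose ratio has logarithmic derivative $\mu$. At each point the flow induces a graded automorphism of the Lie algebra. The graded automorphisms which are isometric on $V_1$ form a compact group, so they have determinant $\pm1$. The Jacobian of the flow is therefore the $Q$-th power of the ratio, and $\dv V=Q\mu$. Since $Q\ne2$, we get $\mu=0$.

Thus the flow consists of local isometries. By Theorem \ref{isom}, $V$ is the sum of a right-invariant field and a generator of graded automorphisms. This holds near the origin, and hence everywhere because $V$ is polynomial. Both assertions follow.
\end{proof}

Solvability with compact support modulo Killing fields is familiar for underdetermined elliptic systems (cf. \cite{De}). Our operator is not elliptic, and we argue algebraically.

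\begin{lemma}\label{solve}
Let $\eta$ be a smooth invariant $1$-form, compactly supported in a connected open set $B\subset G'$. If $\int_{G'}\eta(V)=0$ for all $V\in\cK$, then $\eta=\cS(k)$ for a smooth invariant $k$ compactly supported in $B$.
\end{lemma}

\begin{proof}
Let $\cU$ be the graded algebra of left-invariant differential operators on $G'$. In components,
\[
\cS(k)(X_a)=\sum_{b\le c}D_a^{bc}\,k(X_b,X_c),
\]
where $D_a^{bc}\in\cU$ is homogeneous of degree $2+\nu_a-\nu_b-\nu_c$. Grade the right module $\cU^d$ by lowering degrees in the $a$-th entry by $\nu_a$. The columns $D^{bc}$ are then homogeneous, so they generate a graded submodule $\mathcal R$. Put $\cM=\cU^d/\mathcal R$.

Pair $P\in\cU^d$ with a polynomial field $V$ by $\sum_a(P_a^*V^a)(0)$, where $*$ is the formal adjoint. By the Poincar\'e--Birkhoff--Witt theorem, this pairing is perfect between corresponding graded pieces. The field $V$ annihilates $\mathcal R$ exactly when all left-invariant derivatives of the polynomials $\sum_a(D_a^{bc})^*V^a$ vanish at $0$. This says that $V\in\cK$. Hence $\dim\cM=\dim\cK<\infty$.

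The cokernel of $\cS$ on tensors compactly supported in $B$ is $\cM\otimes_\cU C_c^\infty(B)$. Being graded and finite dimensional, $\cM$ has a flag of submodules whose successive quotients are the trivial module $\R$. Moreover
\[
\R\otimes_\cU C_c^\infty(B)=C_c^\infty(B)\Big/\sum_aX_aC_c^\infty(B)\cong\R,
\]
since a test function of integral zero on a connected open set is the divergence of a compactly supported field. By right exactness of the tensor product, the cokernel has dimension at most $\dim\cK$. On the other hand, integration against $\cK$ maps the cokernel onto $\cK^*$. This map is therefore injective.
\end{proof}

Positivity comes from the next lemma. Its Euclidean analogue in dimension at least three is false, by the Pohozaev identity.

\begin{lemma}\label{positive}
There is a constant positive definite $m\times m$ matrix $\Lambda$ with the following property. For every $e\in C_c^\infty(G')$ there is an invariant symmetric tensor $k_e$, supported in $\supp e$, with $k_e(X_i,X_j)=e\Lambda_{ij}$ for $i,j\le m$ and $\cS(k_e)=0$.
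\end{lemma}

\begin{proof}
We write $k=k_e$. Components which are not listed are zero, apart from those determined by symmetry.

In case (a), take $\Lambda=\mathrm{Id}$ and $k(X_i,T)=p_i$. Then
\[
\cS(k)(X_j)=(1-n)X_je-\sum_ib_{ij}p_i,\qquad\cS(k)(T)=\sum_iX_ip_i .
\]
The choice $p=(1-n)(b^{\mathsf T})^{-1}\nabla e$ kills the first expression. It kills the second because $(b^{\mathsf T})^{-1}$ is skew.

In case (b), take $\Lambda=\mathrm{diag}(1,1,2)$, $k(X_1,T)=-X_2e$ and $k(X_2,T)=X_1e$. The values of $\cS(k)$ on $X_1,X_2,X_3,T$ are
\[
-X_1e+k(X_2,T),\qquad-X_2e-k(X_1,T),\qquad2X_3e-2X_3e,\qquad-[X_1,X_2]e,
\]
and they all vanish.

In case (c), take $\Lambda=\mathrm{diag}(1,2)$ and
\[
k(X_1,Z)=\tfrac12X_2e,\quad k(X_2,Z)=\tfrac12X_1e,\quad k(X_1,T)=X_2X_1e-Ze,\quad k(X_2,T)=-X_1^2e .
\]
Using $[X_1,X_2]=Z$ and $[X_1,Z]e=Te=0$, we find
\begin{align*}
\cS(k)(X_1)&=X_1e+k(X_2,Z)-\tfrac32X_1e=0,\\
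\cS(k)(X_2)&=2X_2e-k(X_1,Z)-\tfrac32X_2e=0,\\
\cS(k)(Z)&=\tfrac12(X_1X_2+X_2X_1)e-k(X_1,T)-\tfrac32Ze=0,\\
\cS(k)(T)&=X_1X_2X_1e-X_1Ze-X_2X_1^2e=(ZX_1-X_1Z)e=0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{conserve}]
Let $V\in\cK$. Take $\chi\in C_c^\infty(G')$ equal to $1$ near $0$, and put $\chi_R=\chi\circ\delta_{1/R}$. For large $R$, \eqref{parts} and \eqref{conf} give
\[
\int_{G'}\cS(\gamma_0)(V)=\int_{G'}\cS(\gamma_0)(\chi_RV)
=-\int_{G'}\Big(\sum_i(X_i\chi_R)\gamma_0(X_i,V)-\frac12(V\chi_R)\tr_H\gamma_0\Big).
\]
By \eqref{decay} and Lemma \ref{killing}, the last integrand is $O(R^{2-2Q'})$, and it lives on a set of measure $O(R^{Q'})$. Since $Q'>2$, the left side is zero. Lemma \ref{solve} now gives $k_1$, compactly supported in $B$, with $\cS(\gamma_0+k_1)=0$.

Choose non-negative $e,\zeta\in C_c^\infty(B')$ with $e=1$ on $B$ and $\zeta=1$ on $\supp e$. Set
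\[
k=k_1+C_1k_e+C_2\,\zeta\sum_{a>m}\theta^a\otimes\theta^a .
\]
The last term does not enter \eqref{S}, so $\cS(\gamma_0+k)=0$. Take $C_1$ so large that $\gamma_0+k$ is positive definite on $H$ over $\supp e$. Then take $C_2$ so large that it is positive definite on all of $TG$ over this compact set. Over the rest of $B'$ we have $\gamma_0+k\ge\gamma_0>0$.
\end{proof}

\section{Harmonic Tubes}\label{s4}

In this section, we construct a harmonic map which is periodic along the line $\exp(\R T)$ and decays away from it. We write $X^J$ for a product of the fields $X_a$, and $|J|$ for its total weight.

\begin{theorem}\label{tube}
There are an integer $L$, a smooth Riemannian metric $g$ on $\R^L$ which is Euclidean near $0$ and outside a compact set, and a smooth harmonic map $\Phi:G\to(\R^L,g)$ such that
\begin{enumerate}[(i)]
\item $\Phi$ is periodic in $t$, is nowhere zero, and is an immersion near the origin;
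\item $|X^J\Phi|\le C_J|x'|^{2-Q'-|J|}$ for $|x'|\ge1$ and every $J$.
\end{enumerate}
\end{theorem}

We first show that, for an embedding, the conservation law is the only obstruction to being harmonic for some target metric. Let $g_0$ be the Euclidean metric, and let $P$ be the quotient of $G$ by a discrete subgroup of $\exp(\R T)$.

\begin{lemma}\label{realize}
Let $\Phi:P\to\R^L$ be smooth, let $O\subset\R^L$ be open, and put $U=\Phi^{-1}(O)$. Assume that $\Phi:U\to O$ is a proper embedding. Assume also that $\Delta_H\Phi$ and the symmetric tensor $k$ have compact support in $U$, and that $\gamma=\Phi^*g_0+k$ is positive definite on $U$ with $\cS(\gamma)=0$. Then $\Phi$ is harmonic for a smooth metric $g$ which equals $g_0$ outside a compact subset of $O$.
\end{lemma}

\begin{proof}
Identify $U$ with its image, and let $\Pi$ be the normal projection of a tubular neighborhood onto $U$. Along $U$, the tensor $g_0+\Pi^*k$ is the direct sum of $\gamma$ and the Euclidean normal metric. Hence $g_1=g_0+\chi\Pi^*k$ is a metric if $\chi$ is a sufficiently narrow cut-off in the normal directions, with $0\le\chi\le1$ and $\chi=1$ near $U$. It satisfies $\Phi^*g_1=\gamma$.

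The covector field $\xi=\cT_{g_1}(\Phi)$ has compact support in $U$. By Lemma \ref{stress} it annihilates $TU$. With another narrow cut-off $\widetilde\chi$, define $q\in C_c^\infty(O)$ by
\[
q(y)=\widetilde\chi(y)\,\frac{2\,\xi_{\Pi y}(y-\Pi y)}{\tr_H\gamma(\Pi y)} .
\]
Along $U$ we have $q=0$ and $\frac12\tr_H\gamma\,dq=\xi$. The metric $g=e^qg_1$ agrees with $g_1+qg_1$ to first order along the image of $\Phi$. By \eqref{q}, $\cT_g(\Phi)=\xi-\xi=0$.
\end{proof}

To embed the $t$-direction we need a decaying function which oscillates in $t$.

\begin{lemma}\label{wave}
Let $\varphi\in C_c^\infty(G')$ be non-negative and not identically zero, and let $B'\Subset G'$. For small $\omega>0$ there is a smooth $w:G\to\mathbb C$, with no zero over $B'$, such that
\[
-\Delta_Hw=\varphi(x')e^{\ii\omega t},\qquad w(x',t)=e^{\ii\omega t}w(x',0),
\]
and every $X^Jw$ decays faster than any power of $|x'|$.
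\end{lemma}

\begin{proof}
If $u$ is continuous off the origin and homogeneous of degree $-\alpha$ with $\alpha>s$, then scaling gives
\begin{equation}\label{line}
\int_\R|u(x\exp(tT))|\,dt\le C|x'|^{s-\alpha}.
\end{equation}
This applies to $\Psi$, since $Q-2-s=Q'-2>0$. So the integral
\[
w(x)=\int_G\Psi(y^{-1}x)\,\varphi(y')\,e^{\ii\omega t(y)}\,dy
\]
converges absolutely. It solves the equation and is smooth by Theorem \ref{fund}. It has the stated dependence on $t$ because $T$ is central. As $\omega\to0$, $w(x',0)$ converges locally uniformly to the same integral with $\omega=0$, which is positive. This gives the absence of zeros.

For large $|x'|$, differentiate under the integral and integrate by parts $j$ times in $t(y)$. Up to a factor of modulus $\omega^{-j}$, this replaces $X^J\Psi$ by $T^jX^J\Psi$. By \eqref{line}, $|X^Jw|\le C\omega^{-j}|x'|^{2-Q'-|J|-sj}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tube}]
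Identify $G'$ with a vector space by exponential coordinates, which are $\Delta_H$-harmonic. By Theorem \ref{kelvin},
\[
\kappa=(\Psi',\ \Psi'\cdot I)
\]
is a nowhere zero injective immersion of $G'\setminus\{0\}$. Its components are $\Delta_H$-harmonic and homogeneous of degree at most $2-Q'$. Choose $\chi_1,\chi_2\in C_c^\infty(G')$ with $\chi_1=1$ near $0$ and $\chi_2=1$ near $\supp\chi_1$, and put
\[
\Phi_0=\big((1-\chi_1)\kappa,\ \chi_2,\ \chi_2x'\big):G'\to\R^{L-2}.
\]
Where $\chi_2\ne0$, the last two entries recover $x'$ smoothly. Near each zero of $\chi_2$, the first entry equals $\kappa$. Thus $\Phi_0$ is an injective immersion. It is nowhere zero and tends to $0$ at infinity, so it is a proper embedding into $\R^{L-2}\setminus\{0\}$.

Fix $\varphi$ as in Lemma \ref{wave}, and open balls $B\Subset B'$ with $\supp\chi_2\cup\supp\varphi\subset B$. Take $\omega$ and $w$ from that lemma. Define
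\[
\Phi=(\Phi_0\circ\pi,\ w):P=G/\exp(2\pi\omega^{-1}\mathbb ZT)\longrightarrow\R^{L-2}\times\mathbb C .
\]
Its lift to $G$ satisfies (ii). The set $F=\Phi_0(G'\setminus B')\cup\{0\}$ is compact. Put $O=(\R^{L-2}\setminus F)\times\mathbb C$. Then $U=\Phi^{-1}(O)$ is the part of $P$ over $B'$. Here $\Phi_0$ embeds the base and $w$ embeds each circle fiber, so $\Phi:U\to O$ is a proper embedding. In particular (i) holds.

The tensor $\gamma_0=\Phi^*g_0$ is invariant, is positive definite over $B'$, and satisfies \eqref{decay} by (ii). Both $\Delta_H\Phi$ and $\cS(\gamma_0)=\la\Delta_H\Phi,d\Phi\ra$ are supported over a compact subset of $B$. Theorem \ref{conserve} provides the tensor $k$ required in Lemma \ref{realize}, and that lemma provides $g$. Since $0\notin O$, the metric $g$ is Euclidean near $0$.
\end{proof}

The image of $\Phi$ is bounded. By identifying opposite faces of a large cube, we may regard the target as a torus.

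\begin{corollary}\label{eps}
There are smooth harmonic maps $\Phi_r$ from $G$ to a fixed closed manifold such that, for the Carnot--Carath\'eodory balls $B_\rho$ about the origin,
\[
E_H(\Phi_r;B_1)\to0\quad\text{and}\quad|d_H\Phi_r|(0)\to\infty\qquad\text{as }r\to0,
\]
while $r^{2-Q}E_H(\Phi_r;B_r)$ is a positive constant. The same holds on every Carnot group which is neither abelian nor $\mathbb H^1$.
\end{corollary}

\begin{proof}
Put $\Phi_r=\Phi\circ\delta_{1/r}$. By (i), (ii) and $Q'>2$, the function $\sup_t|d_H\Phi|^2$ is integrable on $G'$. Hence, for bounded $\Omega$,
\begin{equation}\label{small}
E_H(\Phi_r;\Omega)\le C_\Omega\,r^{Q'-2}.
\end{equation}
The other assertions follow by scaling. For a general group, compose with the map of Lemma \ref{reduce}.
\end{proof}

\section{Singular Sets of Positive Measure}\label{s5}

In this section, we place infinitely many tubes side by side. Call a map essentially discontinuous at a point if its essential oscillation on neighborhoods of that point has a positive lower bound. Our main result is the following.

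\begin{theorem}\label{main}
Let $\widetilde G$ be a Carnot group which is neither abelian nor $\mathbb H^1$, with any inner product on its first layer. There is an integer $D$ with the following property. Let $\widetilde\Omega\subset\widetilde G$ be bounded and open, let $\varepsilon>0$, and let $N$ be a closed manifold of dimension at least $D$. Then there are a smooth metric $h$ on $N$ and smooth harmonic maps $f_l:\widetilde\Omega\to(N,h)$ which converge strongly in $W^{1,2}_H$ to a stationary map $f$. The map $f$ is essentially discontinuous at every point of a relatively closed set $\Sigma\subset\widetilde\Omega$ with $|\widetilde\Omega\setminus\Sigma|<\varepsilon$.

Suppose in addition that $\widetilde G$ has a quotient of type \textup{(a)}, for instance $\widetilde G=\mathbb H^n$ with $n\ge2$. Then $f$ can be chosen in the ordinary Sobolev space $W^{1,1}$, and so that \eqref{stat} converges absolutely and holds for every smooth compactly supported vector field $V$.
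\end{theorem}

On a model group the singular set can be prescribed.

\begin{theorem}\label{model}
Let $\Omega$ be a bounded open subset of a model group $G$, and let $K\subset G'$ be non-empty, compact and nowhere dense. Put $D=d+L+1$. There are a smooth metric $h$ on $\R^D$ and uniformly bounded smooth harmonic maps $f_l:\Omega\to(\R^D,h)$ which converge strongly in $W^{1,2}_H$ to a map $f$. This map is smooth on $\Omega\setminus\pi^{-1}(K)$ and essentially discontinuous at each point of $\Omega\cap\pi^{-1}(K)$. In case \textup{(a)}, also $f_l\to f$ in $W^{1,1}$ and $(f_l^*h)(X_i,X_a)\to(f^*h)(X_i,X_a)$ in $L^1$.
\end{theorem}

We will cut off each tube and absorb the resulting error into the target metric. For this we use graphs in $G\times\R^L$, with coordinates $(x,y)$ and reference metric $h^0=\sum_adx_a^2+g$.

\begin{lemma}\label{cut}
Let $A\subset G'$ be an open ball with center $p$. For small $r>0$ there are a smooth map $v_r:G\to\R^L$ and a smooth symmetric tensor $\ell_r$ on $G\times\R^L$ with the following properties.
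\begin{enumerate}[(i)]
\item The map $v_r$ is supported over a compact subset of $A$. We have $|v_r|\le C_0$ everywhere and $|v_r|\ge c_0>0$ on $\pi^{-1}(p)$, where $c_0$ and $C_0$ depend only on $\Phi$.
\item As $r\to0$, $\ell_r\to0$ in $C^\infty_{loc}$ and $v_r\to0$ in $W^{1,2}_H(\Omega)$. In case \textup{(a)}, also $\int_\Omega|Tv_r|(1+|d_Hv_r|)\to0$.
\item Let $v:G\to\R^L$ be any smooth map which equals $v_r$ over $A$. Then on $\Omega$
\[
\cT_{\ell_r}(\mathrm{id},v)=-\cT_g(v_r),
\]
where the right side is regarded as a covector in the $y$-directions. Moreover $(\mathrm{id},v)^*\ell_r$ does not depend on $v$, and it tends to $0$ uniformly on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\bar p\in\pi^{-1}(p)$, a ball $A_0\Subset A$ about $p$, and $\chi\in C_c^\infty(A,[0,1])$ equal to $1$ near $\overline{A_0}$. Put
\[
v_r(x)=\chi(x')\,\Phi\big(\delta_{1/r}(\bar p^{-1}x)\big).
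\]
Property (i) follows from Theorem \ref{tube}. By the same theorem, every $X^Jv_r$ is $O(r^{Q'-2})$ uniformly over $G'\setminus A_0$. Together with \eqref{small} and bounded convergence, this gives $v_r\to0$ in $W^{1,2}_H(\Omega)$. In case (a), $T$ has weight $2$ and $Q'\ge4$, and scaling gives $\int_\Omega|Tv_r|(1+|d_Hv_r|)=O(r^{Q'-3})$.

The map $v_r$ is harmonic over a neighborhood of $\overline{A_0}$. Over the complement of $A_0$, for small $r$, it takes values where $g$ is Euclidean. Hence
\[
\cT_g(v_r)=\la\xi_r,dy\ra,
\]
where $\xi_r=0$ over $A_0$ and $\xi_r=\Delta_Hv_r$ elsewhere. Write $\eta_r=\la\xi_r,dv_r\ra=\sum_a\eta_{r,a}\,dx_a$. Both $\xi_r$ and $\eta_r$ are smooth and tend to $0$ in $C^\infty_{loc}(G)$.

Fix $\zeta\in C_c^\infty(G)$ equal to $1$ on $\Omega$, and set
\[
\psi_{r,a}(x)=\int_G\Psi(z^{-1}x)(\zeta\eta_{r,a})(z)\,dz,\qquad
k_r=\sum_a\big(dx_a\otimes d\psi_{r,a}+d\psi_{r,a}\otimes dx_a\big).
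\]
Convolution with $\Psi\in L^1_{loc}$ is continuous from $C_c^\infty$ to $C^\infty$, so $k_r\to0$ in $C^\infty_{loc}$. By \eqref{polar} and \eqref{coord}, $\cS(k_r)=-\eta_r$ on $\Omega$. Define
\[
\ell_r=k_r+\frac2m\,q_r\sum_i\theta^i\otimes\theta^i,\qquad q_r(x,y)=\la\xi_r(x),\,y-v_r(x)\ra,
\]
where $k_r$ and the $\theta^i$ are pulled back from $G$. Then $\ell_r\to0$ in $C^\infty_{loc}$, which completes (ii).

If $v=v_r$ over $A$, then $q_r$ vanishes on the graph of $v$. So $(\mathrm{id},v)^*\ell_r=k_r$, and $dq_r=\la\xi_r,dy\ra-\eta_r$ along the graph. Lemma \ref{stress}, applied to the identity of $G$, gives $\cT_{k_r}(\mathrm{id},v)=\cS(k_r)$. Using \eqref{q}, we obtain on $\Omega$
\[
\cT_{\ell_r}(\mathrm{id},v)=\cS(k_r)-dq_r=-\la\xi_r,dy\ra.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Since $K$ is compact and nowhere dense, there is a bounded sequence of distinct points $p_j\in G'\setminus K$ whose set of accumulation points is $K$. Choose pairwise disjoint balls $A_j$ with center $p_j$ and radius less than $\frac12\mathrm{dist}(p_j,K)$. They form a locally finite family in $G'\setminus K$.

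We add a coordinate $\sigma$, so that all the approximating maps have the same target $\R^D=G\times\R^L\times\R$. Let $\beta_j(\sigma)$ be smooth, equal to $1$ for $\sigma\le\frac54\,2^{-j}$ and to $0$ for $\sigma\ge\frac74\,2^{-j}$. Let $\vartheta\in C_c^\infty(\R^D)$ equal $1$ near $\overline\Omega\times\{|y|\le C_0\}\times[0,1]$.

Apply Lemma \ref{cut} to $A_j$, and write $v_j$ and $\ell_j$ for the result at $r=r_j$. Given $c>0$, choose $r_j$ so small that each of
\[
\|\vartheta\beta_j\ell_j\|_{C^j},\qquad\|v_j\|_{W^{1,2}_H(\Omega)},\qquad\sup_\Omega|(\mathrm{id},v_j)^*\ell_j|
\]
is at most $c\,2^{-j}$. In case (a), require the same of $\int_\Omega|Tv_j|(1+|d_Hv_j|)$. For small $c$,
\[
h=h^0+d\sigma^2+\vartheta\sum_{j\ge1}\beta_j(\sigma)\ell_j
\]
is a smooth Riemannian metric. Put
\[
f_l=\Big(\mathrm{id},\ \sum_{j\le l}v_j,\ 2^{-l}\Big),\qquad f=\Big(\mathrm{id},\ \sum_{j\ge1}v_j,\ 0\Big).
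\]
The $v_j$ have disjoint supports, so these maps are uniformly bounded. By the choice of the $r_j$, $f_l\to f$ in $W^{1,2}_H(\Omega)$.

Near the image of $f_l$ we have $h=h^0+d\sigma^2+\sum_{j\le l}\ell_j$. By \eqref{coord} and the disjointness of the supports,
\[
\cT_{h^0+d\sigma^2}(f_l)=\sum_{j\le l}\cT_g(v_j).
\]
By Lemma \ref{cut}(iii), the term $\cT_{\ell_j}(f_l)$ cancels $\cT_g(v_j)$. Since $\cT$ is linear in the metric, $\cT_h(f_l)=0$.

The sum defining $f$ is locally finite off $\pi^{-1}(K)$, so $f$ is smooth there. Let $x\in\Omega\cap\pi^{-1}(K)$. Every neighborhood of $x$ meets some line $\pi^{-1}(p_j)$, so it contains an open set on which $|\sum v_j|>c_0/2$. It also contains an open set lying over $A_j\setminus\pi(\supp v_j)$ for some $j$, and there $\sum v_j=0$. Thus $f$ is essentially discontinuous at $x$.

Finally,
\[
f_l^*h=\sum_adx_a^2+\sum_{j\le l}\big(v_j^*g+(\mathrm{id},v_j)^*\ell_j\big).
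\]
In case (a), our choice of $r_j$ makes the $(X_i,X_a)$-components of this series absolutely summable in $L^1(\Omega)$, and it makes $\sum v_j$ absolutely summable in $W^{1,1}(\Omega)$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varpi:\widetilde G\to G$ be given by Lemma \ref{reduce}, with $G$ of type (a) when this is possible. Put $\Omega=\varpi(\widetilde\Omega)$. The push-forwards of Haar measure on $\widetilde\Omega$ to $G$ and to $G'$ have bounded densities. We can therefore choose a non-empty compact nowhere dense set $K\subset G'$, such as a product of Cantor sets of large measure, for which
\[
\Sigma=\widetilde\Omega\cap(\pi\circ\varpi)^{-1}(K)
\]
satisfies $|\widetilde\Omega\setminus\Sigma|<\varepsilon$.

Take the maps of Theorem \ref{model} and compose them with $\varpi$. The smooth maps remain harmonic by Lemma \ref{reduce}. All the convergences persist because the density is bounded. Since $\varpi$ is a submersion, the limit is essentially discontinuous at every point of $\Sigma$.

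Multiply $(\R^D,h)$ by a Euclidean factor to reach the dimension of $N$. All images lie in one ball. Identify a larger ball with a coordinate ball of $N$, and extend the metric from a neighborhood of the smaller one by a partition of unity. The limit is now a strong limit of smooth harmonic maps into a closed manifold, so it is stationary.

In case (a), let $V$ be any smooth compactly supported field on $\widetilde\Omega$. Identity \eqref{stat} holds for each $f_l\circ\varpi$. Its integrand is a combination of the functions $(f_l^*h)(X_i,X_a)\circ\varpi$ with bounded coefficients independent of $l$. These functions converge in $L^1$, so \eqref{stat} holds for the limit.
\end{proof}

\end{document}
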